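\documentclass[aps,twocolumn]{revtex4}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\ket}[1]{\left|#1\right\rangle}
\newcommand{\bra}[1]{\left\langle#1\right|}
\newcommand{\SW}{\mathrm{SWAP}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\tO}{\tilde O}

\begin{document}

\title{The Computational Power of the $J_1$--$J_2$ Heisenberg Chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hamiltonian dynamics is known to remain BQP-complete under translational and rotational invariance, but the qubit Hamiltonian used to show this has 106-body terms. We prove that two-body exchange between first and second neighbours is enough. The uniform spin-$\frac12$ Heisenberg chain with $J_2/J_1=1/4$ performs any quantum computation with polynomial overhead, starting from a product of single-spin states. It needs no fields, no control and no couplings that depend on the problem. The data are carried by magnons at the top of the band, and the program consists of pulses of long-wavelength magnons that Bragg scatter them. The answer can be read from nearest-neighbour spin correlations. The only qubit chain with both symmetries and a shorter range is the integrable Heisenberg chain.
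\end{abstract}

\maketitle

\section{Introduction}

A symmetry restricts the Hamiltonians that one may write down, so it is natural to ask whether enough symmetry forces their dynamics to be classically tractable. Kay \cite{Kay} showed that translational and rotational invariance together do not. He built a universal nearest-neighbour chain of 31-level spins, and encoded each spin in 53 qubits to obtain rotational invariance. The resulting Hamiltonian has 106-body terms. This leaves open whether the two symmetries help for interactions simple enough to describe a magnet.

Other work has simplified such constructions without rotational invariance. Vollbrecht and Cirac \cite{VC} used 30 levels, and Nagaj and Wocjan \cite{NW} reduced this to 10. Smaller dimensions were reached by weakening translational invariance \cite{CL,WL}, and translationally invariant inputs have been studied recently \cite{DCST}. On the rotationally invariant side, the encoding method was extended to ground state problems \cite{Kay2}, and Heisenberg interactions are universal on a square lattice if their strengths are tailored to the computation \cite{CMP}. We know of no earlier universality result for a two-body qubit chain with both symmetries.

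In this paper we study the single Hamiltonian
\begin{equation}
H=\sum_x(1-\SW_{x,x+1})+\tfrac14(1-\SW_{x,x+2}). \label{eq:H}
\end{equation}
Up to a constant, $H$ is $-2\sum_x(\vec S_x\cdot\vec S_{x+1}+\frac14\vec S_x\cdot\vec S_{x+2})$, a standard non-integrable spin chain \cite{Shiraishi}.

\begin{theorem}\label{thm}
Let $\mathcal C$ be a quantum circuit with at most $s$ qubits and $s$ gates, which accepts the input $\ket{0\ldots0}$ with probability $P_{\mathcal C}$. In time $\poly(s,1/\epsilon)$ one can classically compute a chain length and an evolution time $t$, both $\poly(s,1/\epsilon)$, a product $\psi_0$ of single-spin states, and a set $I$ of sites, such that $\psi=e^{-iHt}\psi_0$ has these properties.
\begin{enumerate}
\item[(i)] If the spins in $I$ are measured in the $Z$ basis, the probability that at least one is down is within $\epsilon$ of $P_{\mathcal C}$.
\item[(ii)] $\sum_{x\in I}\langle\psi|1-\SW_{x,x+1}|\psi\rangle$ is within $\epsilon$ of $4P_{\mathcal C}$.
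\end{enumerate}
This holds for open and periodic boundaries, and with $-H$ in place of $H$.
\end{theorem}

Local Hamiltonians can be simulated efficiently on a quantum computer \cite{Lloyd}. Deciding whether the probability in (i) is above $2/3$ or below $1/3$, with length and time given in unary, is therefore BQP-complete.

Equation (\ref{eq:H}) has no room for a clock or a read head, so we compute by scattering. This approach is due to Childs, Gosset and Webb \cite{CGW}, and was developed in \cite{Bao,Plinko}. In those works the program is written in the graph or the couplings. Arunachalam et al.\ \cite{Imp} send it in as a stream of wave packets, which meets a fixed impurity. Our chain has no impurity, so some magnons must act as the mirrors and beam splitters for others. We borrow the mechanism from Bragg scattering of atoms by light \cite{Bragg}.

In Sec.~\ref{sec:2} we solve the two-magnon problem and design an ideal computer. In Sec.~\ref{sec:3} we prove that $H$ runs it.

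\section{A Magnon Interferometer}\label{sec:2}

$H$ annihilates the all-up state and conserves the number of down spins, or magnons. One magnon of momentum $k$ has energy and velocity
$$
\varepsilon(k)=4-(1+\cos k)^2,\qquad v(k)=\varepsilon'(k).
$$
Thus $v(k)\approx4k$ near $k=0$, whereas $v(\pi+q)\approx-q^3$. The quartic top of the band is the reason for choosing $J_2/J_1=1/4$.

Fix a small $p>0$. We call magnons of momentum $O(p)$ \emph{photons}, and those of momentum $\pi+O(p)$ \emph{atoms}. Put $u=v(p)\approx4p$ and $v_0=v(\pi-p)\approx p^3$.

The next lemma uses the usual two-magnon ansatz (see, for example, \cite{Arlego}). That non-quadratic dispersion can give non-trivial threshold scattering is known from \cite{Wang}.

\begin{lemma}\label{lem:two}
For small $p$, each incoming pair below has an exact stationary solution with three terms: the incoming wave, a transmitted wave of amplitude $\tau$, and one other.
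\begin{enumerate}
\item[(a)] For two photons with distinct momenta in $[-2p,2p]$, $|\tau|=1$. If the momenta differ by at least $p$, then $\tau=1+O(p)$.
\item[(b)] For atoms of momenta $\pi-p$ and $\pi+p$, $\tau=-i+O(p)$.
\item[(c)] For a photon $k$ and an atom $\pi+q$, with $p/2\le|k|\le2p$ and $|q|\le4p$, the third term is a reflected wave with photon momentum $k'=-k+O(p^3)$ and amplitude $\rho$, where
$$
\tau=1-3i|k|+O(p^2),\qquad \rho=i|k|+O(p^2).
$$
\end{enumerate}
In (a) and (b) the third term has a bounded coefficient and decays with the separation at a rate of at least $p/2$.
\end{lemma}

\begin{proof}
For $x<y$ write the wave function as $e^{iP(x+y)/2}g(y-x)$. The wave $e^{i(k_1x+k_2y)}$ has $P=k_1+k_2$ and $g(d)=\lambda^d$, with $\lambda=e^{i(k_2-k_1)/2}$. The transmitted wave is $\lambda^{-d}$. For $d\ge3$, any $\lambda^d$ solves the eigenvalue equation with energy
$$
5-2\cos\tfrac P2\,(\lambda+\lambda^{-1})-\tfrac12\cos P\,(\lambda^2+\lambda^{-2}).
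$$
A second root $\lambda'$ has the same energy if
$$
\lambda+1/\lambda+\lambda'+1/\lambda'=-4\cos\tfrac P2/\cos P .
$$
Subtracting the free equation from the true one at $d=2$ and $d=1$ shows that $g=\lambda^d+\tau\lambda^{-d}+c\lambda'^d$ is an exact solution when the two functionals
\begin{align*}
C_1&=g(2)-g(0)\cos P,\\
C_2&=4g(1)-4g(0)\cos\tfrac P2+[g(1)-g(-1)]\cos P
\end{align*}
vanish. Write $C_j[\lambda]$ for their values on $\lambda^d$.

(a) Here $\lambda=e^{-iq}$ with $q=(k_1-k_2)/2>0$, and $\lambda'=2\sqrt2-3+O(p^2)$ is real. With $\gamma=12\sqrt2-16\neq0$, we have $C_1[\lambda']=-\gamma+O(p^2)$ and $C_2[\lambda']=\gamma+O(p^2)$. Eliminating $c$ gives $\tau=-\bar Y/Y$, where
$$
Y=C_1[e^{iq}]C_2[\lambda']-C_2[e^{iq}]C_1[\lambda'].
$$
The real part of $Y$ is $O(p^2)$, and the imaginary part is $8\gamma q(1+O(p^2))$. The claims on $\tau$ follow, and $C_1=0$ gives $c=O(p)$.

(b) Take $P=0$ and $\lambda=-e^{ip}$. Then $\lambda'=-e^{-\kappa}$ with $\cosh\kappa=2-\cos p$, so $\kappa=p+O(p^3)$. Up to corrections $O(p)$ in their coefficients, the equations $C_1/2p=0$ and $C_2/8=0$ read
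$$
i-i\tau-c=0,\qquad 1+\tau+c=0.
$$
This system is non-singular and gives $\tau=-i$.

(c) By reflection symmetry take $k>0$, with the photon on the left. The atom's energy varies by only $O(p^4)$, so conservation of energy and momentum has a solution $k'=-k+O(p^3)$. We have $P=\pi+k+q$, $\lambda=ie^{i\alpha}$ and $\lambda'=ie^{i\alpha'}$, where $\alpha=(q-k)/2$ and $\alpha'=\alpha+k-k'$. Expanding,
\begin{align*}
C_1[\lambda]&=-2i\alpha-2kq+O(p^3),\\
C_2[\lambda]&=2i+4k+O(p^2).
\end{align*}
The values on $1/\lambda$ are the complex conjugates. Also $C_1[\lambda']=-2i\alpha'+O(p^2)$ and $C_2[\lambda']=2i+O(p)$. With $c=\rho$ and relative corrections $O(p)$, the equations are
$$
\alpha(\tau-1)-\alpha'\rho=-2ikq,\qquad (\tau-1)-\rho=-4ik .
$$
Since $\alpha'-\alpha=2k+O(p^3)$, the system is non-singular after the first equation is divided by $k$. It gives $\rho=ik$ and $\tau=1-3ik$, up to $O(p^2)$.
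\end{proof}

Write $e^{i\theta}$ for the transmission amplitude of photons $p$ and $-p$, so that $\theta=O(p)$. The reflections that we need are
\begin{align}
(\pm p,\pi\mp p)&\to(\mp p,\pi\pm p), \label{eq:res}\\
(\pm p,\pi\pm p)&\to(\mp p',\pi\pm q'), \label{eq:off}
\end{align}
where $p'=p+5p^3+O(p^5)$ and $q'=2p+p'$. Process (\ref{eq:res}) reverses an atom, and it is stimulated when both photon modes are occupied. Process (\ref{eq:off}) is noise. Photons therefore act weakly on atoms, while two atoms acquire a phase of order one when they cross.

\subsection{A Toolbox of Magnon Gadgets}\label{sec:tool}

Mark \emph{vertices} along the chain at a spacing $a$. A wave packet at a vertex can hold an atom in the state $\ket\rightarrow$ (momentum $\pi-p$) or $\ket\leftarrow$ (momentum $\pi+p$). For now, assume that two operations are available.
\begin{itemize}
\item \emph{Flight.} Every packet moves a chosen number of vertices in its own direction. Any two atoms that cross acquire a factor $-i$.
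\item \emph{Rotation.} At one chosen vertex we apply $e^{i\alpha\sigma_\phi}$, where $\sigma_\phi=e^{i\phi}\ket\leftarrow\bra\rightarrow+\mathrm{h.c.}$
\end{itemize}
We will ensure that no two atoms share a vertex at the start or end of a flight.

Start with right-moving packets, called \emph{rails}, spaced by $4a$. Three consecutive rails form a \emph{cell}. They are labelled $0,1,2$ and hold at most one atom between them. A rotation with $\alpha=\pi/2$ reverses a lone packet with any desired phase, so two reversals give a phase gate on a rail. By reversing either one rail or all the others, we can move that rail in either direction relative to the array.

\emph{Gates within a cell.} Take two neighbouring rails of a cell. Reverse the right one and fly for a distance $2a$, so that they meet at a vertex, and apply a rotation there. Reverse every packet, fly for $2a$, and turn the left-moving packets round. The array is restored. Together with the phase gates, this gives any unitary on the two rails, and hence any unitary on the three rails of a cell.

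\emph{Gates between cells.} Take rails $A$ and $B$ in different cells. Move $A$ through the array to a point $2a$ beyond $B$, and back. Then move it to a point $2a$ short of $B$, and back. Each rail in between is crossed four times and $B$ is crossed twice. The result is a factor $-1$ exactly when $A$ and $B$ are both occupied, which is a controlled-$Z$ gate.

\emph{Finding an atom.} A product state cannot put exactly one atom in a wide packet. Instead, rail 0 of every cell starts in a coherent state with small mean occupation $\mu$. Given an accuracy $\delta$, assign a group of $G$ cells to each logical qubit, with
$$
\mu=\frac{\delta^2}{s\ln(s/\delta^2)},\qquad G=\Big\lceil\frac{\ln(s/\delta^2)}{\mu}\Big\rceil .
$$
The probability that some cell has two or more atoms is at most $sG\mu^2=O(\delta^2)$, and we project this component away. The probability that some group is empty is at most $se^{-\mu G}\le\delta^2$. The mean number of atoms is $\nu=O(s\log(s/\delta))$.

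A controlled-$Z$ between two Hadamard gates swaps rails 0 and 2 of cell $j$, conditioned on rail 0 of cell $i$ being occupied. Within each group apply this for $j=2,\ldots,G$ in turn, and for all $i<j$. By induction on $j$, the first atom of the group stays in rail 0 and every other atom moves to rail 2.

We may assume that $\mathcal C$ consists of one-qubit gates and controlled-$Z$ gates. Apply a one-qubit gate to rails 0 and 1 of every cell in its group. Apply a controlled-$Z$ to every pair of rails labelled 1, one from each of the two groups. Only the first atom of each group is affected, so every occupation pattern with no empty group runs $\mathcal C$. Different patterns stay orthogonal. At the end, the rails labelled 1 in the output group hold at most one atom, and they hold one with probability $P_{\mathcal C}+O(\delta^2)$.

Let $M=\poly(s,1/\delta)$ bound the number of rails, the number of rotations, and the total flight length in units of $a$.

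\section{Computation by Hamiltonian Evolution}\label{sec:3}

We now replace each rotation by a train of photon pulses, all present in the initial state. Each pulse has mean photon number $n$ and width $W$, and each atom packet has width $w$. The parameters will be chosen in the order $M,n,1/p,w$, each polynomially large in the previous ones. Set
$$
W=nw,\qquad a=10W,\qquad \ell=w^{3/4}.
$$
The atoms stay in an interval of length $X=O(Ma)$, the \emph{register}, which we take to include a margin $a$ at each end.

We use two abbreviations for errors. The symbol $\tO$ hides a factor $\poly(n,M,\log w)$, and no power of $1/p$. The symbol $\eta$ stands for any quantity bounded by $\poly(n,M,1/p)\,w^{-1/8}$. All these polynomials, and the constants $C$, are independent of the instance.

\subsection{The Initial State}

It is convenient to describe magnons as classical particles with amplitudes. Let
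$$
\mathcal K=\{\pm p,\ \pm p',\ \pi\pm p,\ \pi\pm q'\}.
$$
A \emph{ballistic state} is a vector in the bosonic Fock space over $L^2(\mathbb R\times\mathcal K)$. Its $N$-particle part is a symmetric function $f(\xi)$ of the positions and momenta $\xi=(z_i,k_i)_{i\le N}$.

Let $b(z)\propto(1-4z^2)_+^3$ have unit $L^2$ norm, and put $b_w(z)=w^{-1/2}b(z/w)$. Let $m(z)\propto b(z/\ell)$ have unit integral. At time $t$, define a map into $\ell^2(\mathbb Z)$ by
$$
(Ag)(x)=\sum_{k\in\mathcal K}e^{i(kx-\varepsilon(k)t)}\int m(x-z)\,g(z,k)\,dz .
$$
The operator $AA^\dagger$ is the Fourier multiplier $\sum_{k\in\mathcal K,\,j\in\mathbb Z}|\hat m(\,\cdot-k+2\pi j)|^2$. Here $|\hat m(\omega)|\le\min(1,C/\ell|\omega|)$, and the elements of $\mathcal K$ are at least $p^3$ apart. Hence
\begin{equation}
\|A\|^2\le1+C(\ell p^3)^{-2}. \label{eq:A}
\end{equation}

For a function $F$ on $\mathbb Z^N$, let $[F]$ be the spin state with amplitude $(N!)^{-1/2}\sum_{\pi\in S_N}F(x_{\pi(1)},\ldots,x_{\pi(N)})$ for down spins at $x_1<\dots<x_N$. Then $\|[F]\|\le\|F\|$. Define $\Phi f=[A^{\otimes N}f]$ for $N\le N_{\max}$, and $\Phi f=0$ for larger $N$. We will have $N_{\max}=\poly(n,M,1/p)$, so $\|\Phi\|\le1+\eta$ by (\ref{eq:A}). The time argument of $\Phi$ is left implicit. Every evolution below conserves the total particle number, so the cutoff commutes with all of them.

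An \emph{atom mode} is a translate of $b_w$ with momentum $\pi\pm p$. A \emph{pulse} is a translate of $b_W$ with momentum $\pm p$. We call a ballistic state \emph{standard} if it occupies only a given list of $\poly(n,M,1/p)$ such modes, where modes of equal momentum have disjoint supports.

Divide time into windows of length $T=20X/u$, with centres $t_j$. A \emph{shot} in window $j$ at the vertex $y_j$ consists of two pulses $R_j$ and $L_j$, of momenta $p$ and $-p$. They are placed so that under free motion their amplitudes at time $t_j$ are
\begin{equation}
\beta_R=\sqrt n\,e^{i\phi}\,b_W(z-y_j),\qquad \beta_L=\sqrt n\,b_W(z-y_j). \label{eq:beta}
\end{equation}
A rotation $e^{i\alpha\sigma_\phi}$, with $0\le\alpha<2\pi$, is allotted $\lfloor\alpha/pn\rfloor$ shots in consecutive even-numbered windows. The total number of shots is $K=O(M/pn)$. A flight over a distance $d$ is allotted a time $d/v_0$ with no shots, rounded to a whole number of windows.

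The schedule has three properties.
\begin{itemize}
\item The pulses of shot $j$ meet the register only within a time $2X/u$ of $t_j$.
\item During window $j$ those pulses, and any photons reflected from them, stay within $18X$ of the centre of the register. All other pulses are more than $25X$ from it.
\item $R_j$ and $L_{j'}$ cross within a time $2X/u$ of $(t_j+t_{j'})/2$, which is the centre of a window. No crossing of pulses is therefore in progress at the boundary of a window.
\end{itemize}

Let $g$ be the sum of all pulse amplitudes at time zero and of the amplitudes $\sqrt\mu\,b_w$ in the rails labelled 0. Let $f_0$ be the coherent state of $g$, and put $N_{\max}=10\|g\|^2$. The initial state of the chain is
\begin{equation}
\psi_0=\bigotimes_x\frac{\ket\uparrow+(Ag)(x)\ket\downarrow}{\sqrt{1+|(Ag)(x)|^2}} . \label{eq:init}
\end{equation}
Without its cutoff, $\Phi f_0$ is exactly a positive multiple of $\psi_0$, with squared norm $e^{-\|g\|^2}\prod_x(1+|Ag(x)|^2)$. This is within $\eta$ of 1, because $g$ is a sum of separated bumps that vary on the scale $w$ or longer. The Chernoff bound controls the cutoff, so
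$$
\|\psi_0-\Phi f_0\|\le\eta+e^{-\Omega(n)} .
$$
The total time and the region visited by the packets are both at most $\poly(n,M,1/p)\,w$. We take the chain longer than this region. All our approximate solutions are supported inside it, so the boundary conditions play no part.

\subsection{Ballistic Evolution}

Say that a time interval \emph{realises} an operator $\mathcal U$ with error $e$, on a given subspace of ballistic states, if there are linear maps $\Psi(t)$ from that subspace to spin states with
\begin{multline*}
\|\Psi(t_{\rm in})-\Phi\|+\int\|(i\partial_t-H)\Psi(t)\|\,dt\\
+\|\Psi(t_{\rm out})-\Phi\,\mathcal U\|\le e .
\end{multline*}
These are operator norms. By Duhamel's formula, the true evolution then takes $\Phi f$ to within $e\|f\|$ of $\Phi\,\mathcal Uf$.

Let $N_R$, $N_L$ and $N_A$ count right-moving photons, left-moving photons and atoms. Let $\mathcal R$ be the sum, over all photon--atom pairs, of the following map. If the photon is at $z$ and the atom at $y$, move the photon to $2y-z$ and change the two momenta by (\ref{eq:res}) or (\ref{eq:off}). Let $\mathcal F$ translate every photon by $uT$ in its direction of motion, leaving the atoms in place.

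\begin{lemma}\label{lem:step}
(a) Consider standard states with $N\le N_{\max}$ and $N_A\le M$, and an interval of length at most $\poly(n,M,1/p)\,w$ in which no photon meets an atom. The interval realises free motion, with a factor $\tau$ for each crossing of two particles, with error $\eta$.

(b) Consider standard states of the two pulses of one shot and of atom modes at the vertices. Suppose that $N_R+N_L\le10n$, $N_A\le M$, and each vertex holds at most one atom. The window of the shot realises
\begin{equation}
\mathcal F\left[e^{i\theta N_RN_L}+ip\,\mathcal R-3ip(N_R+N_L)N_A\right] \label{eq:shot}
\end{equation}
with error $\tO(p^2)+\eta$.

In both cases $\Psi(t)$ is supported within $O(\ell)$ of the classical trajectories.
\end{lemma}

We will construct a solution for each classical initial condition and superpose them. The next lemma bounds such superpositions without a loss that is exponential in $N$. An affine bijection has \emph{bounded distortion} if its linear part and the inverse of that part have norm $O(1)$.

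\begin{lemma}\label{lem:sup}
Fix a time $t$, a set $E$ of $O(1)$ particles, their momenta, and an affine bijection $y$ of $\mathbb R^E$ with bounded distortion. Suppose that
$$
F_\xi(x)=F'_\xi(x_E)\prod_{i\notin E}m(x_i-z_i-v(k_i)t)\,e^{i(k_ix_i-\varepsilon(k_i)t)},
$$
where $F'_\xi$ is supported within $O(\ell)$ of $y(z_E)$ and $\|F'_\xi\|\le\Lambda\ell^{-|E|/2}$. Then for $N\le N_{\max}$ and any coefficient function $c$,
$$
\Big\|\int c(\xi)F_\xi\,d\xi\Big\|\le C\Lambda\|c\| .
$$
\end{lemma}

\begin{proof}
Fix $x_E$. In the remaining variables, the integral is $A^{\otimes(N-|E|)}$ applied to a translate of $\int c\,F'_\xi(x_E)\,dz_E$. Only a volume $O(\ell^{|E|})$ of $z_E$ contributes, so
$$
\Big|\int c\,F'_\xi(x_E)\,dz_E\Big|^2\le C\ell^{|E|}\int|c|^2|F'_\xi(x_E)|^2dz_E .
$$
Sum over $x_E$, integrate over the other variables, and use (\ref{eq:A}).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:step}]
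Fix $N$ and take $\|f\|=1$. Probabilities refer to the distribution $|f(\xi)|^2$.

\emph{Histories.} Starting from $\xi$, let the particles move at their velocities $v(k_i)$. When two meet, they pass through each other with amplitude $\tau$. A photon and an atom may instead reflect, with amplitude $\rho$. The \emph{order} of a history is its number of reflections. Only order 0 occurs in (a). In (b) the atoms never meet each other.

Lemma \ref{lem:two} covers every collision in histories of order at most 1. A history of order $j\le2$ has amplitude $O(p^j)$, because the photon--photon factors have modulus 1 and $p$ is small compared with the inverse number of other collisions.

Once the reflecting pairs and the momenta are specified, the positions at time $t$ are an affine function of the initial positions. We call this function, extended to all $t$, a \emph{branch}. There are polynomially many branches of order at most 2 that affect different particles or affect them differently. Each has bounded distortion, since all speeds are $O(p)$ and the relative speed before and after a reflection is of order $p$.

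\emph{Bad initial conditions.} The occupied modes $e_j$ are orthonormal and satisfy $\sum_j|e_j(z,k)|^2\le C/w$. By Cauchy--Schwarz, the joint density of any $r$ particles is at most $(C/w)^r$. The separations of two different pairs are linearly independent functions of the positions. So, on a fixed branch and at a fixed time,
\begin{align}
\Pr[\text{a given pair is within }d]&\le B\,d/w, \label{eq:p1}\\
\Pr[\text{two given pairs are within }d]&\le B\,(d/w)^2. \label{eq:p2}
\end{align}
Here $B=\poly(n,M,1/p)$ in (a), and $B=\tO(1)$ in (b).

Let $D$ be a large constant times $\ell$. Call $\xi$ \emph{good} if, in each of its histories of order at most 1,
\begin{itemize}
\item no pair is within $D$ at the start or the end;
\item no pair with equal velocities is ever within $D$;
\item two different pairs are never within $D$ together.
\end{itemize}
Apply (\ref{eq:p1}) to the first two conditions. For the third, apply (\ref{eq:p2}) with $d=O(\ell)$ on a grid of times of spacing $\ell$. A union bound shows that bad $\xi$ have probability at most $\poly(n,M,1/p)\,\ell/w$. Removing them changes $f$ by $\eta$. For good $\xi$, collisions are complete and occur one at a time.

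\emph{The approximate solution.} For good $\xi$ we construct a spin state $\Psi_\xi(t)$, and set $\Psi(t)f=\int_{\rm good}f(\xi)\Psi_\xi(t)\,d\xi$. Between collisions, each history contributes a packet. This is its amplitude, times its plane wave, times the envelope $\prod_im(x_i-z_i)$ carried along its branch. The packet is supported within $O(\ell)$ of the classical configuration.

During a collision we modify the packet in the two coordinates $x<y$ of the colliding pair. The co-moving coordinates of the other particles are parameters. Let $h(x,t)$ be the value of the incoming envelope on the diagonal $x=y$. Take the stationary solution of Lemma \ref{lem:two}, and multiply each of its waves by an envelope. A wave with velocities $(v_1,v_2)$ receives
$$
h(x-v_1r,\,t-r),\qquad r=\frac{y-x}{v_2-v_1}.
$$
The decaying term receives $h(x,t)$, cut off smoothly at $y-x$ of order $\ell$. All these envelopes agree on the diagonal.

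When the classical particles are still a sufficiently large multiple of $\ell$ apart, this expression is just the incoming packet. When they have separated by the same distance, it is the sum of the outgoing packets. We choose $D$ much larger than this distance, so the pieces join continuously and no other pair is in contact.

Packets of order 2 are removed before they can collide. Suppose that one is created at time $t_*$. Let $d$ be the smaller of $X$ and the least separation of any other pair at that time. Then $d\ge D$. Put $\Delta=d/20p$, and multiply the packet by $\chi((t-t_*)/\Delta)$. Here $\chi$ is smooth, equal to 1 below $1/2$ and to 0 above 1. All speeds are below $5p$, so other pairs stay at least $d/2$ apart while the packet survives. The damping starts after the collision has finished, and ends before the window does.

\emph{The residual.} Apart from the damping, $(i\partial_t-H)\Psi_\xi$ has two sources. Each derivative of an envelope costs a factor $O(1/\ell)$.

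First, a wave whose envelope moves at the group velocity solves the free equation up to second derivatives, by Taylor's theorem. This gives terms of the form in Lemma \ref{lem:sup} with $\Lambda=O(\ell^{-2})$.

Second, at separations 1 and 2, and in the decaying term, we may replace all the envelopes by $h(x,t)$ at the cost of a first derivative. The stationary equation then holds exactly, apart from the exponentially small effect of the cutoff. The error is confined to a layer of width $O(1/p)$ in $y-x$, with exponential tails, rather than a width $\ell$. Hence $\Lambda=O(p^{-1/2}\ell^{-3/2})$.

In each term, $E$ consists of the particles that have reflected, the colliding pair if there is one, and the particle being differentiated. Group the terms by $E$, the momenta in $E$ and the branch. There are polynomially many groups. Lemma \ref{lem:sup} bounds the time integral of these residuals by
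$$
\poly(n,M,1/p)\,w\,\ell^{-3/2}=\eta .
$$
At the final time all collisions are complete, so this proves (a).

For the damping term in (b), fix $t$, the two reflecting pairs, and a dyadic range $\Delta\in[\Delta_0,2\Delta_0]$. The term is a packet with coefficient $O(p^2/\Delta_0)$. It vanishes unless $0\le t-t_*\le2\Delta_0$. In that case, on the parent branch at time $t$, the colliding pair is within $O(p\Delta_0)$. If $d<X$, so is one other pair. By (\ref{eq:p2}) this has probability $\tO((p\Delta_0/w)^2)$. The same bound is trivial if $d=X$. Lemma \ref{lem:sup} therefore bounds the term by
$$
\frac{p^2}{\Delta_0}\,\tO\Big(\frac{p\Delta_0}{w}\Big)=\tO\Big(\frac{p^3}{w}\Big).
$$
There are $\tO(1)$ choices of pairs and dyadic ranges, and $T=\tO(w/p)$. The time integral is $\tO(p^2)$.

\emph{The final state in (b).} In the history of order 0, every photon crosses every atom and every photon of the opposite direction. The amplitude is
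$$
e^{i\theta N_RN_L}-3ip(N_R+N_L)N_A+\tO(p^2).
$$
The atoms move by only $v_0T=\tO(p^2w)$. Since $f$ is smooth on the scale $w$, holding them in place costs $\tO(p^2)$.

A history of order 1 has amplitude $ip+\tO(p^2)$, unless a photon of momentum $\pm p'$ overtakes one of momentum $\pm p$. Their relative speed is $O(p^3)$, so they would end within $\tO(p^2w)$ of each other. By (\ref{eq:p1}) this has probability $\tO(p^2)$. Replacing every amplitude of order 1 by $ip$ thus costs $\tO(p^2)$, by Lemma \ref{lem:sup}. Restoring the bad $\xi$ costs $\eta$.

Finally, fix the reflecting pair. Its exact branch differs from the map in $\mathcal F\mathcal R$ by a displacement $\tO(p^2w)$, and its envelope is smeared over $O(\ell)$. Regard $f$ as a function of these two positions, with values in the $L^2$ space of the other variables. Its gradient is $O(w^{-2})$, and its support has area $\tO(w^2)$. Using (\ref{eq:A}) in the other variables, the two differences change the state by $\tO(p^2+\ell/w)$. Summing over pairs gives the term $ip\,\mathcal F\mathcal R$.
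\end{proof}

The two parts of Lemma \ref{lem:step} can be used together. In the window of a shot, apply (b) to the register and its two pulses, and apply (a) to all the other pulses. The two approximate solutions have well separated supports, with only up spins between them. On their tensor product $H$ acts as a sum of two terms, one for each factor. The errors therefore add, up to a constant. They are bounds in operator norm, so the two factors may be entangled.

\subsection{From Pulses to Gates}

We claim that at each step of the schedule the chain is close to $\Phi f$, where
\begin{equation}
f=\mathcal D\ket{\text{pulses}}\otimes\ket\varphi,\qquad
\mathcal D=e^{i\theta\sum N_{R_j}N_{L_{j'}}} . \label{eq:ideal}
\end{equation}
Here $\ket{\text{pulses}}$ is the freely translated coherent state, and the sum runs over the pairs of pulses that have already crossed. The vector $\ket\varphi$ is the state of the ideal computer, up to a phase that depends only on $N_A$. The operator $\mathcal D$ need not be close to the identity, which is why we keep it exactly.

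\emph{Flights and idle windows.} Apply Lemma \ref{lem:step}(a). All crossings of occupied packets are complete, so the factors $\tau$ depend only on occupation numbers. Photon crossings update $\mathcal D$. Each atom crossing gives $-i+O(p)$. The rounding of a flight, or an idle window between shots, displaces the atoms by $\tO(p^2w)$, and recentring them costs $\tO(p^2)$. Over the whole schedule these errors total $\tO(p)+\eta$.

\emph{Shots.} Consider shot $j$. Restricting to $N_{R_j}+N_{L_j}\le10n$, and later removing the restriction, costs $e^{-\Omega(n)}$. This is below $p^2$ for our parameters. It remains to evaluate (\ref{eq:shot}) on (\ref{eq:ideal}).

Decompose $f$ orthogonally according to the photon numbers of all the other pulses. In each component $R_j$ and $L_j$ are in a coherent state $\ket\beta$, given by (\ref{eq:beta}) with shifted phases. So far $R_j$ has crossed exactly the earlier left-moving pulses, and $L_j$ the earlier right-moving ones. The relative phase is therefore $\phi+\phi'$, with
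$$
\phi'=\theta\sum_{j'<j}(N_{L_{j'}}-N_{R_{j'}}).
$$
The photon numbers are independent Poisson variables of mean $n$. Hence $\phi'$ has mean zero, and its root mean square is $O(p\sqrt{nK})=O(\sqrt{pM})$.

For an atom at $y$, the part of $\mathcal R$ that reflects a right-moving photon changes the atom's momentum and sends $\ket\beta$ to $c^\dagger(g_y)\ket\beta$. Here $c^\dagger$ is the creation operator, and $g_y(z)=\beta_R(2y-z)$ carries the outgoing momentum. For any coherent state,
$$
c^\dagger(g_y)\ket\beta=\langle\beta,g_y\rangle\ket\beta+\ket\perp,
$$
where $\ket\perp$ has norm $\|g_y\|=\sqrt n$.

The overlap $\langle\beta,g_y\rangle$ vanishes for process (\ref{eq:off}), since the momentum $-p'$ is unoccupied. It also vanishes if the atom is not at the vertex $y_j$, since $g_y$ and $\beta_L$ then have disjoint supports. For process (\ref{eq:res}) at $y_j$ it equals
$$
n\,e^{i(\phi+\phi')}\,(1+O(w/W)).
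$$
Left-moving photons give the Hermitian conjugate. Recall that $w/W=1/n$. On the state $f$ we may therefore replace $\mathcal R$ by $n\sigma_\phi$ at the vertex $y_j$, with error $O(M\sqrt n+n\sqrt{pM})$. We may also replace $(N_R+N_L)N_A$ by $2nN_A$, with error $O(M\sqrt n)$.

Up to $\tO(p^2)$, the shot thus updates $\mathcal D$, translates the pulses, and multiplies $\ket\varphi$ by
$$
e^{ipn\sigma_\phi}\,e^{-6ipnN_A}.
$$
This preserves the form (\ref{eq:ideal}). The error for one shot is
$$
O\big(pM\sqrt n+pn\sqrt{pM}\big)+\tO(p^2)+\eta .
$$
The useful angle grows as $n$, while the leading error grows only as $\sqrt n$. After $\lfloor\alpha/pn\rfloor$ shots we have the required rotation, with a further error of at most $pn$.

\emph{Total error.} Sum over the $K=O(M/pn)$ shots, and include the initial projection of Sec.~\ref{sec:tool}. The final state satisfies
\begin{equation}
\|\psi-\Phi f\|\le O\Big(\delta+\frac{M^2}{\sqrt n}+\sqrt{pM^3}\Big)+\tO(p)+\eta . \label{eq:total}
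\end{equation}
Take $n=\lceil M^4/\delta^2\rceil$, then $p=(\delta/nM)^{c_1}$, and then $w=p^{-c_2}$. For a sufficiently large constant $c_1$, followed by a sufficiently large constant $c_2$, the right side is $O(\delta)$ for all small $\delta$. There is no circularity, because $\tO$ depends on $w$ only through its logarithm.

All lengths and times are now $\poly(s,1/\delta)$. The amplitudes in (\ref{eq:init}) are explicit, and can be computed to any inverse polynomial accuracy.

\emph{Readout.} Let $I$ consist of the sites within $w$ of the final positions of the output rails. Write $f=f_{\rm no}+f_{\rm yes}$, according to whether those rails hold an atom. The spins in $I$ are all up in $\Phi f_{\rm no}$, and one of them is down in $\Phi f_{\rm yes}$. Since $\|\Phi\|\le1+\eta$, the two outcomes have probabilities at most $1-P_{\mathcal C}+O(\delta)$ and $P_{\mathcal C}+O(\delta)$. These probabilities sum to 1, which proves Theorem \ref{thm}(i).

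\subsection{Rotational Invariance}

The measurement in (i) singles out an axis. Part (ii) removes this, using
$$
\mathcal O=\sum_{x\in I}(1-\SW_{x,x+1}).
$$
The norm of $\mathcal O$ is too large for (\ref{eq:total}) to control its expectation directly. We use instead that $0\le\mathcal O\le H$, and that the photons carry almost no energy.

Let $\mathcal E$ multiply a ballistic state by $\sum_i\varepsilon(k_i)$. For a standard state $f$ of norm at most 1,
$$
\|H\Phi f-\Phi\,\mathcal Ef\|\le\eta .
$$
To see this, discard the $\xi$ in which two particles are within $D$. By (\ref{eq:p1}) this costs $\eta$, since $\|H\|\le5N$ on $N$ magnons. On the remaining packets $H$ acts freely, and Taylor's theorem and Lemma \ref{lem:sup} apply with $\Lambda=O(1/\ell)$. For the final state, the same argument gives
$$
\|\mathcal O\Phi f-2(1+\cos p)\Phi f_{\rm yes}\|\le\eta .
$$
Hence $\langle\Phi f|\mathcal O|\Phi f\rangle=4P_{\mathcal C}+O(\delta)$.

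Each atom has energy at most 4, and the photons together have energy $O(p^2N_{\max})=O(1)$. The number of atoms is Poisson with mean $\nu$ before any projection. Thus $\|H\Phi f\|$ and $\|H\psi\|=\|H\psi_0\|$ are both $O(\nu)$; the exponentially small tail of $\psi_0$ above $N_{\max}$ does not affect this. It follows that
$$
\|\mathcal O^{1/2}(\psi-\Phi f)\|^2\le\|\psi-\Phi f\|\,\|H(\psi-\Phi f)\|=O(\delta\nu).
$$
Therefore $\langle\psi|\mathcal O|\psi\rangle=4P_{\mathcal C}+O(\sqrt{\delta\nu})$. As $\nu=O(s\log(s/\delta))$, a choice $\delta=\poly(\epsilon/s)$ proves (ii).

Finally, $H$ and both observables are real in the $Z$ basis. Replacing $\psi_0$ by its complex conjugate gives the same statistics under $-H$. This completes the proof of Theorem \ref{thm}.

By (ii), estimating $\langle\vec S_x\cdot\vec S_{x+1}\rangle$ at time $t$ to inverse polynomial precision is BQP-hard, under a reduction that makes one query for each $x\in I$. These correlations do not change if $\psi_0$ is averaged over global rotations. The problem thus remains hard when the Hamiltonian, the observable and the separable initial state are all rotationally invariant.

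\section{Conclusions}

We have shown that one fixed Heisenberg chain, with either sign of the coupling, has BQP-complete dynamics. Compared with \cite{Kay}, the interactions are two-body instead of 106-body, and they reach only second neighbours. The initial state is a product over single spins instead of 53-qubit blocks. A rotationally invariant operator on two qubits is a combination of the identity and the swap, so the range can be reduced further only if the integrable Heisenberg chain is itself universal.

Grouping the spins in pairs turns (\ref{eq:H}) into a translationally invariant nearest-neighbour chain of four-level systems, compared with the ten levels of \cite{NW}. That construction starts from computational basis states, however, whereas ours needs general product states.

The polynomial overhead is of high degree, and we have not tried to reduce it. The proof also uses the ratio $J_2/J_1=1/4$ in an essential way. The quartic band edge keeps the atoms almost stationary during a shot, and gives the phase $-i$ in Lemma \ref{lem:two}(b). It remains open whether the chain is universal at other ratios, whether computational basis states suffice, and whether the ground state results of \cite{Kay,Kay2} extend to so simple an interaction.

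\end{document}
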